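\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{algo}{Algorithm}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\G}{\mathcal G}
\newcommand{\C}{\mathcal C}
\newcommand{\M}{\mathcal M}
\newcommand{\J}{\mathcal J}
\newcommand{\ham}{\operatorname{ham}}
\newcommand{\en}{\operatorname{end}}

\title{Finding Hidden Cycles and Counting Hamiltonian Cycles\\ in a Random Graph}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study two algorithmic problems about long cycles in the Erd\H{o}s--R\'enyi graph $\G(n,p)$. First, a cycle is planted on $k$ random vertices. We show that a cycle of length $k$ can be found in expected polynomial time, for every $k$ and every $p$. For $k=n$ this is the hidden Hamiltonian cycle problem of Broder, Frieze and Shamir, who solved it when $np$ exceeds a large constant. Second, nothing is planted. We give a fully polynomial randomized approximation scheme for the number of Hamiltonian cycles, and an almost uniform sampler, which work with high probability for every $p$, including at the Hamiltonicity threshold. Both results use one Markov chain on unions of paths and cycles. The analysis combines trail decompositions of symmetric differences, a tilted generating function, and a random walk on P\'osa rotations.
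\end{abstract}

\section{Introduction}

Deciding whether a graph has a Hamiltonian cycle is NP-complete. In the worst case, one cannot expect to find such a cycle efficiently or to estimate how many there are. Random graphs are more forgiving. With high probability (whp), $\G(n,p)$ is Hamiltonian as soon as its minimum degree is two, which happens at $np=\log n+\log\log n+O(1)$ \cite{KS,Bol}. A Hamiltonian cycle can then be found in polynomial time \cite{BFF}. This leaves two basic questions unanswered.

The first concerns sparser graphs, which contain a Hamiltonian cycle only if one is planted. Broder, Frieze and Shamir \cite{BFS} asked whether random edges can hide such a cycle from an efficient algorithm. They showed that $\G(n,\lambda/n)$ cannot when $\lambda$ is a sufficiently large constant. At the other end, Gaudio, Sandon, Xu and Yang \cite{GSXY} showed that a cycle planted on $\delta n$ vertices can be recovered almost exactly, in polynomial time, if $\lambda<(\sqrt{2\delta}+\sqrt{1-\delta})^{-2}$. For $\delta=1$ this threshold is $1/2$. Above it, recovery is impossible. The graph still contains a Hamiltonian cycle, but to our knowledge no efficient way to find one was known between $1/2$ and the large constant.

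The second question is counting. A fully polynomial randomized approximation scheme (FPRAS) for Hamiltonian cycles is known for dense random digraphs \cite{FS}, for graphs of minimum degree at least $(1/2+\alpha)n$ \cite{DFJ}, and for random regular graphs of fixed degree \cite{FJMRW}. In $\G(n,p)$, Janson \cite{Jan} found the limiting distribution of the count for $p\gg n^{-1/2}$. Near the threshold, Glebov and Krivelevich \cite{GK} determined it up to a factor $e^{o(n)}$. We know of no earlier FPRAS in that range. We therefore ask:
\begin{center}
\textit{At which densities can hidden cycles be found, and Hamiltonian cycles be counted, efficiently?}
\end{center}
In both cases the answer is: at all of them. Let $\C_k$ be the set of $k$-cycles in $K_n$, where $3\le k\le n$.

\begin{definition}[Hidden cycle model]
Choose $H^*\in\C_k$ uniformly at random. In the \emph{unweighted model} we observe $G=G_0\cup H^*$, where $G_0\sim\G(n,p)$ is independent of $H^*$. In the \emph{weighted model} each pair $e$ has two known laws $P_e$ and $Q_e$. Given $H^*$, we observe independent variables $\xi_e$, with law $P_e$ if $e\in H^*$ and $Q_e$ otherwise.
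\end{definition}

\subsection{Main results}

\begin{theorem}\label{thm:find}
There is a randomized algorithm which, given $k$ and a graph $G$ from the unweighted model, always outputs a cycle of length $k$ in $G$. Its expected running time, over the input and its own coins, is $n^{O(1)}$, uniformly in $k$ and $p\in[0,1]$. The same holds if $G_0$ is uniform among graphs with any given number of edges.
\end{theorem}

The algorithm is a Metropolis process. This contrasts with planted cliques, where the Metropolis process can fail even though the clique is far larger than any natural one \cite{Jer}. Our second result concerns the unplanted graph. Write $\ham(G)$ for the number of Hamiltonian cycles of $G$.

\begin{theorem}\label{thm:count}
There are randomized algorithms, running in time polynomial in $n$ and $1/\epsilon$, with the following property. For every $p=p(n)$, whp $G\sim\G(n,p)$ is such that, for all $\epsilon\in(0,1)$:
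\begin{enumerate}
\item[(a)] the first outputs a number within a factor $1\pm\epsilon$ of $\ham(G)$ with probability at least $3/4$;
\item[(b)] if $\ham(G)>0$, the output of the second is within total variation distance $\epsilon$ of a uniformly random Hamiltonian cycle of $G$.
\end{enumerate}
\end{theorem}

The method also applies to inference. For $k=n$, Bagaria, Ding, Tse, Wu and Xu \cite{BDTWX} showed that a linear program attains the exact recovery threshold of the weighted model, under conditions on the laws. The next result covers all laws and all noise levels.

\begin{theorem}\label{thm:posterior}
In the weighted model, there is an algorithm that uses $(n/\epsilon)^{O(1)}$ arithmetic operations on the likelihood ratios $\frac{dP_e}{dQ_e}(\xi_e)\in[0,\infty]$ and outputs $\widehat H$ with
\[
d_{\rm TV}\big((\xi,\widehat H),(\xi,H^*)\big)\le\epsilon .
\]
Consequently, the optimal probability of exact recovery and the optimal expected number of misclassified edges can each be attained to within $\epsilon$ in polynomial time.
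\end{theorem}

\begin{remark}
The exponents in our running times are absolute constants. They are large, and we have not tried to reduce them.
\end{remark}

\subsection{Analytical and algorithmic innovations}

Two ingredients of our analysis have counterparts in \cite{GSXY}. The difference of two graphs of maximum degree two splits into trails, and XOR'ing along these trails turns one graph into the other while creating few degree-one vertices. The graphs may differ in size, and a suitable tilt in a generating function makes this harmless. In \cite{GSXY} similar tools show that every large union of cycles is close to the planted one, which is true only below the recovery threshold. We show that one can move efficiently among all such unions, which is true at every density.

\paragraph{A chain of XOR moves}
Our algorithms XOR one edge at a time onto a union of paths and cycles. The trail decomposition gives canonical paths for this chain, so it mixes rapidly on every graph. This step is not new in substance. It is the method of Jerrum and Sinclair \cite{JS}, in the form developed by McQuillan \cite{McQ} and Huang, Lu and Zhang \cite{HLZ}, and we include a proof of the weighted version that we need. As in \cite{DFJ,FJMRW}, the remaining task is to show that single cycles have inverse polynomial stationary probability. This is where our contribution lies.

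\paragraph{Generating function approach}
The planted law is the null law biased by the total weight of the $k$-cycles. This standard identity makes the expected \emph{reciprocal} of their stationary probability at most a ratio of two first moments. We tilt the generating function of all unions of paths and cycles so that its largest term has $k$ vertices. The ratio is then $O(n^2)$, whatever the noise.

\paragraph{Opening cycles and joining paths}
Without planting there is no such identity. We open the cycles of a state one at a time, and then join the resulting paths. There are typically about $\log n$ cycles, so we can afford to lose only a constant factor in each step. For opening, we use a first moment normalized by an increasing random variable. For joining, we show that a random walk on P\'osa rotations \cite{Posa} spreads two path ends over a constant fraction of all pairs. A union bound of the kind used for boosters in \cite{LS} then shows that the right proportion of these pairs are edges.

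\subsection{Organization}
Section~\ref{sec:chain} analyzes the chain. Section~\ref{sec:planted} proves Theorems~\ref{thm:find} and~\ref{thm:posterior}, and Section~\ref{sec:count} proves Theorem~\ref{thm:count}. Section~\ref{sec:disc} lists open problems. Routine random graph estimates are in Appendix~\ref{app:typical}.

\section{Trail decompositions and proof of rapid mixing}\label{sec:chain}

We identify subgraphs of $K_n$ with their edge sets, and put $N=\binom n2$. Let $\mathcal S$ be the set of subgraphs of maximum degree at most two, and let $\en(S)$ be the number of degree-one vertices of $S$. Given \emph{activities} $a_e\in[0,\bar a]$, where $\bar a\ge1$, define
\[
w(S)=n^{-\en(S)}\prod_{e\in S}a_e,\qquad
\Omega=\{S\in\mathcal S:w(S)>0\},\qquad
\pi(S)=\frac{w(S)}{w(\Omega)}.
\]
The weight of a family is the sum of the weights of its members.

\begin{algo}[XOR chain]\label{alg}
Start from $S=\emptyset$. In each step, choose one of the $N$ pairs $e$ uniformly. If $S'=S\Delta\{e\}$ lies in $\Omega$, move to $S'$ with probability $\frac12\min\{1,w(S')/w(S)\}$.
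\end{algo}

\begin{proposition}\label{prop:mix}
\begin{enumerate}
\item[(a)] After $(n\bar a)^{O(1)}\log(2/\epsilon)$ steps, the law of the state is within total variation distance $\epsilon$ of $\pi$.
\item[(b)] The expected time to hit a nonempty set $\mathcal T\subseteq\Omega$ is at most $(n\bar a)^{O(1)}/\pi(\mathcal T)$.
\end{enumerate}
\end{proposition}

We first describe the difference graph, following \cite{Kot}; a similar decomposition appears in \cite{GSXY}. Let $X,Y\in\mathcal S$ and $D=X\Delta Y$. Call the edges of $X\setminus Y$ \emph{old} and those of $Y\setminus X$ \emph{new}. A \emph{pairing} $\sigma$ groups the edges of $D$ at each vertex $v$ as follows.
\begin{itemize}
\item If $\{\deg_Xv,\deg_Yv\}=\{0,2\}$, the two edges at $v$ form a pair.
\item Otherwise, as many old edges as possible are paired with new edges. At most one edge is left single.
\end{itemize}
There are two choices at $v$ if $\deg_Dv\ge3$, and one otherwise. Hence there are $2^{q(D)}$ pairings, where $q(D)$ counts the vertices with $\deg_Dv\ge3$.

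\begin{lemma}\label{lem:diff}
There is an ordering $e_1,\dots,e_m$ of $D$, depending only on $D$ and $\sigma$, with the following properties. Put $E_j=\{e_1,\dots,e_j\}$, $S_j=X\Delta E_j$ and $S_j^*=Y\Delta E_j$. Let $W_j$ be the set of vertices at which some pair has exactly one edge in $E_j$.
\begin{enumerate}
\item[(i)] $|W_j|\le2$, and $W_0=W_m=\emptyset$.
\item[(ii)] If $v\notin W_j$, the degrees of $v$ in $S_j$ and $S_j^*$ are its degrees in $X$ and $Y$, in some order.
\item[(iii)] If $v\notin W_j$, then $S_j$ and $S_j^*$ leave at most two possibilities for $\sigma$ at $v$, and only one if $\deg_Dv\le2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Following the pairs decomposes $D$ into open and closed trails. List the trails one after another, choosing their order, directions and starting points by a fixed rule, with each open trail starting at one of its ends. Then $E_j$ contains at most one trail partially. It can split only the pairs at the two ends of that partial trail, which proves (i).

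Flipping an old--new pair does not change the degrees at $v$. Flipping a single edge, or a pair of the first kind, exchanges the two degrees. This proves (ii).

For (iii), note that $D=S_j\Delta S_j^*$. If $\deg_Dv=2$, the two edges are always paired. If $\deg_Dv\ge3$, every pair at $v$ is an old--new pair that $E_j$ does not split, so it has one edge in $S_j$ and one in $S_j^*$. The edges of $D$ at $v$ are divided $2+1$ or $2+2$ between these two sets, which leaves two possibilities.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:mix}]
The chain is lazy and reversible with respect to $\pi$. Its Dirichlet form is
\[
\mathcal E(\varphi)=\frac1{2Nw(\Omega)}\sum_{\{Z,Z'\}}\min\{w(Z),w(Z')\}\,\big(\varphi(Z)-\varphi(Z')\big)^2,
\]
where the sum is over pairs of states that differ in one edge.

Given $X,Y\in\Omega$, choose $\sigma$ uniformly. Obtain $Z_j$ and $Z_j^*$ from $S_j$ and $S_j^*$ by deleting all edges that meet $W_j$. At most $8$ edges are deleted from each, and both results lie in $\Omega$ by (ii). We have $Z_0=X$, $Z_m=Y$ and $|Z_{j-1}\Delta Z_j|\le17$. Pass from $Z_{j-1}$ to $Z_j$ by first deleting and then adding edges, one at a time. After erasing loops, this gives a random path from $X$ to $Y$ in $\Omega$ of length at most $34n$.

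Suppose the path visits $Z$. Then $Z\subseteq S_j$ and $|S_j\setminus Z|\le25$ for some $j$. As multisets, $S_j+S_j^*=X+Y$. By (i) and (ii), $\en(S_j)+\en(S_j^*)\le\en(X)+\en(Y)+4$. Deleting an edge creates at most two degree-one vertices, so
\[
w(X)w(Y)\le\bar a^{33}n^{70}\,w(Z)\,w(Z_j^*).
\]
Given $Z$ and $Z_j^*$, there are $n^{O(1)}$ possibilities for $(S_j,S_j^*,W_j,j)$. For each of them, (iii) leaves $O(2^{q(D)})$ possibilities for $\sigma$. Each of these determines $E_j$, hence $X$ and $Y$, and is chosen with probability $2^{-q(D)}$. Summing over $Z_j^*$ gives
\begin{equation}\label{eq:load}
\sum_{X,Y}w(X)w(Y)\,\PP(\text{the path visits }Z)\le(n\bar a)^{O(1)}w(Z)\,w(\Omega).
\end{equation}
Now apply Cauchy--Schwarz to $\varphi(X)-\varphi(Y)$ along the path. For each step $\{Z,Z'\}$, use \eqref{eq:load} at the state of smaller weight. This yields
\[
\operatorname{Var}_\pi\varphi\le\tau\,\mathcal E(\varphi),\qquad \tau=(n\bar a)^{O(1)}.
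\]

Since states have at most $n$ edges, $1/\pi(\emptyset)=w(\Omega)\le(n^2\bar a)^n$. After $s$ steps the total variation distance is at most $\pi(\emptyset)^{-1/2}e^{-s/\tau}$, which proves (a).

If $\varphi$ vanishes on $\mathcal T$, then $\operatorname{Var}_\pi\varphi\ge\pi(\mathcal T)\,\E_\pi\varphi^2$ by Cauchy--Schwarz. So the transition operator killed on $\mathcal T$, which is positive semidefinite, has norm at most $1-\pi(\mathcal T)/\tau$ on $L^2(\pi)$. The probability of avoiding $\mathcal T$ for $s$ steps is therefore at most $\min\{1,\pi(\emptyset)^{-1/2}e^{-s\pi(\mathcal T)/\tau}\}$. Summing over $s$ proves (b).
\end{proof}

\section{Generating function bounds and proof that hidden cycles can be found}\label{sec:planted}

Write $(n)_m=n(n-1)\cdots(n-m+1)$, and define
\[
g(x,y)=\sum_{S\in\mathcal S}x^{|S|}y^{\en(S)},\qquad \theta=\frac1{n-k+1}.
\]

\begin{lemma}\label{lem:gf}
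We have $g(\theta,1/n)\le e(n+1)(n)_k\,\theta^k$.
\end{lemma}

\begin{proof}
Suppose $S$ has $m$ non-isolated vertices and $2i$ vertices of degree one. Then $|S|=m-i$. Orient each component, and close each of the $i$ paths with a marked arc. This encodes $S$ as a permutation of $m$ vertices with $i$ marked arcs. Hence
\[
g(x,y)\le\sum_{m=0}^n(n)_m\sum_i\binom mi x^{m-i}y^{2i}
=\sum_{m=0}^n(n)_m\,x^m\Big(1+\frac{y^2}{x}\Big)^m .
\]
For $x=\theta\ge1/n$ and $y=1/n$, the last factor is at most $e$. The ratio of $(n)_m\theta^m$ to its predecessor is $(n-m+1)/(n-k+1)$, so this sequence is largest at $m=k$.
\end{proof}

\begin{lemma}\label{lem:planted}
In the weighted model, suppose $P_e\ll Q_e$ for all $e$. Put $\ell_e=\frac{dP_e}{dQ_e}(\xi_e)$ and $a_e=\theta\ell_e$. Then $\pi(\,\cdot\mid\C_k)$ is the posterior law of $H^*$, and
\[
\E\big[1/\pi(\C_k)\big]\le8n^2 .
\]
\end{lemma}

\begin{proof}
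For $H\in\C_k$ we have $w(H)=\theta^k\prod_{e\in H}\ell_e$, which gives the first claim. Let $\PP$ be the law of $\xi$, and let $\QQ=\prod_eQ_e$. Then
\[
\frac{d\PP}{d\QQ}=\frac{w(\C_k)}{\theta^k|\C_k|}.
\]
In particular $w(\C_k)>0$ almost surely under $\PP$. Under $\QQ$ the $\ell_e$ are independent with mean one. Since $|\C_k|=(n)_k/(2k)$, Lemma~\ref{lem:gf} gives
\[
\E_\PP\frac{w(\Omega)}{w(\C_k)}
\le\frac{\E_\QQ\,w(\Omega)}{\theta^k|\C_k|}
=\frac{g(\theta,1/n)}{\theta^k|\C_k|}
\le2ek(n+1)\le8n^2. \qedhere
\]
\end{proof}

For $k=\delta n$ with $\delta<1$ and $p=\lambda/n$, the activity of an observed edge is $\theta/p\approx1/(\lambda(1-\delta))$. This is the pole of the factor that counts unplanted segments in the generating function of \cite{GSXY}.

\begin{proof}[Proof of Theorem~\ref{thm:find}]
Let $M$ be the number of edges of $G$, and put $\hat p=(M-k+1)/(N-k+1)$. Give the edges of $G$ activity $\theta/\hat p\le N$, and all other pairs activity zero. Run Algorithm~\ref{alg} until it hits $\C_k$.

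In both versions of the theorem, the law of $G_0$ depends only on its number of edges. So, given $M$, the pair $(G,H^*)$ is uniform among pairs with $H^*\subseteq G$ and $|G|=M$. We may therefore fix $M$, and assume that $G_0\sim\G(n,\hat p)$ conditioned on $|G|=M$.

Without the conditioning, this is the weighted model with $P_e$ the point mass at $1$ and $Q_e=\mathrm{Bern}(\hat p)$. Our activities are those of Lemma~\ref{lem:planted}. By that lemma and Proposition~\ref{prop:mix}(b), the expected hitting time is $n^{O(1)}$. Finally, $M-k$ is a mode of $\mathrm{Bin}(N-k,\hat p)$. So the event $|G|=M$ has probability at least $1/(N+1)$, and conditioning on it multiplies the bound by at most $N+1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:posterior}]
Put $\gamma=\epsilon/(5N)$, and replace each $Q_e$ by $(1-\gamma)Q_e+\gamma P_e$. This changes the law of $(\xi,H^*)$ by at most $\epsilon/5$ in total variation, and likewise the law of $(\xi,\widehat H)$ for any algorithm. It thus suffices to achieve error $3\epsilon/5$ in the new model. There $P_e$ is absolutely continuous, and the likelihood ratio is $\ell_e/(1-\gamma+\gamma\ell_e)\le1/\gamma$.

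Use the activities of Lemma~\ref{lem:planted}. With probability at least $1-\epsilon/5$ we have $\pi(\C_k)\ge1/R$, where $R=40n^2/\epsilon$. By Proposition~\ref{prop:mix}(a), we can draw $\lceil R\log(5/\epsilon)\rceil$ independent samples from $\pi$ with total error $\epsilon/5$. Output the first sample that lies in $\C_k$. For exact samples, one exists except with probability $\epsilon/5$, and it has the posterior law. This proves the first claim.

For the second, draw $r$ samples with accuracy $\epsilon'$. Jointly with $\xi$, they are within $r\epsilon'$ of $r$ exact posterior samples. For exact samples, the empirical law is within $r^{-1/2}$ of the posterior in expected $\ell^2$ distance. So the most frequent sample loses at most $2r^{-1/2}$ against the optimal probability of exact recovery. Similarly, a majority vote on an edge loses at most $r^{-1/2}$ against the Bayes rule for that edge. Take $r=\lceil(4N/\epsilon)^2\rceil$ and $\epsilon'=\epsilon/(2Nr)$.
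\end{proof}

\section{Opening and joining to count Hamiltonian cycles}\label{sec:count}

In this section $G\sim\G(n,p)$ and $d=np$. We regard each $S\in\mathcal S$ as spanning, and count isolated vertices as paths. Thus $S$ has $n-|S|$ paths. Define
\[
\Phi(G)=\sum_{S\in\mathcal S,\ S\subseteq G}n^{-2(n-|S|)}.
\]

\begin{theorem}\label{thm:ratio}
There is an absolute constant $C$ such that, for every $p=p(n)$, whp either $G$ has a vertex of degree at most one or $\Phi(G)\le n^C\ham(G)$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:count}]
If some degree is at most one, then $\ham(G)=0$. Otherwise, give the edges of $G$ activity $x$ and all other pairs activity zero, and write $Z(x)=w(\Omega)$. At $x=n^2$, Theorem~\ref{thm:ratio} gives
\[
\pi(\C_n)=\frac{n^{2n}\ham(G)}{Z(n^2)}\ge\frac{\ham(G)}{\Phi(G)}\ge n^{-C}.
\]
By Proposition~\ref{prop:mix}(a), rejection sampling proves (b). Sampling also estimates $\pi(\C_n)$ to relative error $\epsilon/10$.

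We estimate $Z(n^2)$ by annealing, as in \cite{JS}. At $x_0=\epsilon/(10N)$ we have $1\le Z(x_0)\le e^{\epsilon/10}$. Increase $x$ to $n^2$ in $O(n\log(n/\epsilon))$ steps with $x_{j+1}/x_j\le1+1/n$. The ratio $Z(x_{j+1})/Z(x_j)$ is the mean of $(x_{j+1}/x_j)^{|S|}\in[1,e]$ under $\pi$ at activity $x_j$. So polynomially many samples estimate the product of these ratios to relative error $\epsilon/10$. This proves (a).
\end{proof}

We use the following classical facts \cite{KS,Bol}. For every $p$, whp $G$ is Hamiltonian or has a vertex of degree at most one, and the latter holds whp if $d\le\log n$. So assume from now on that $d\ge\log n$ and that $n$ is large. Put
\[
t=\Big\lceil\frac{2\log n}{\log d}\Big\rceil\le\frac{3\log n}{\log d},\qquad
i_0=\min\Big\{n,\frac{12n}{t}\Big\}.
\]
A \emph{forest} will mean a member of $\mathcal S$ without cycles. For $i\ge1$, let $f_i$ be the number of forests in $G$ with $i$ paths, and put $f_0=\ham(G)$.

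\begin{lemma}[Joining paths]\label{lem:join}
There is an absolute constant $K\ge1$ such that whp, if $G$ has minimum degree at least two, then
\[
f_i\le\frac{Kn}{p\,i^2}\,f_{i-1}\qquad\text{for all }1\le i\le i_0 .
\]
\end{lemma}

With this $K$, define $\alpha_i=\prod_{h=1}^i\frac{ph^2}{Kn}$ and $\Psi(G)=\sum_{1\le i\le i_0}\alpha_if_i$.

\begin{lemma}[Opening cycles]\label{lem:open}
Whp $\Phi(G)\le1+n^{O(1)}\Psi(G)$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:ratio}]
Suppose the minimum degree is at least two. By Lemma~\ref{lem:join}, $\alpha_if_i\le f_0$ for $i\le i_0$, so $\Psi(G)\le n\ham(G)$. Also $\ham(G)\ge1$ whp. Now apply Lemma~\ref{lem:open}.
\end{proof}

It remains to prove the two lemmas. Call a vertex \emph{low} if its degree in $G$ is less than $d/100$. Let $A_G$ be the adjacency matrix, and $\mathbf 1$ the all-ones vector. The following is proved in Appendix~\ref{app:typical}.

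\begin{lemma}\label{lem:typical}
There is an absolute constant $C_0$ such that whp:
\begin{enumerate}
\item[(P1)] every degree is at most $10d$;
\item[(P2)] no two low vertices are within distance $4$, and no low vertex lies on a cycle of length at most $4$;
\item[(P3)] $\|A_G-p\mathbf 1\mathbf 1^{\!\top}\|\le C_0\sqrt d$;
\item[(P4)] if $U$ is the vertex set of a cycle and $|U|\le n/2$, at least $d|U|/500$ edges leave $U$;
\item[(P5)] if $d\le\log^2n$, every set $U$ with $|U|\le\log n$ spans at most $2|U|$ edges.
\end{enumerate}
\end{lemma}

\subsection{Opening the cycles}

\begin{proof}[Proof of Lemma~\ref{lem:open}]
\emph{Subgraphs with many components.}
Let $c(n,r)$ be the number of permutations of $[n]$ with $r$ cycles. Evaluating $\sum_rc(n,r)y^r=y(y+1)\cdots(y+n-1)$ at $y=\sqrt n$ gives $c(n,r)\le(2n)^nn^{-r/2}$. By the encoding in Lemma~\ref{lem:gf}, at most $\binom ni c(n,r)$ members of $\mathcal S$ have $r$ components of which $i$ are paths. Components number more than $i_0$ only if $i_0=12n/t$, and then $n^{-i_0/2}\le d^{-2n}$. So the expected contribution to $\Phi(G)$ of such subgraphs is at most
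\[
n(2n)^nd^{-2n}\sum_i\binom ni n^{-2i}p^{n-i}\le en(2/d)^n=o(1).
\]
Whp this contribution is at most $1$.

\emph{The opening process.}
Let $S\subseteq G$ have at most $i_0$ components. While $S$ has a cycle of length at most $n/2$, perform the following step. Choose such a cycle uniformly. Choose uniformly an edge $az$ of $G$ with $a$ on the cycle and $z$ off it. Delete an edge $ab$ of the cycle. If $z$ has degree two, also delete an edge $zz'$. Then add $az$. The vertices $b$ and $z'$ are chosen by any fixed rule.

A step has type I if it deletes two edges, and then it increases the number of paths by one. Otherwise it has type II, and the number of paths is unchanged. No step creates a cycle. At the end at most one cycle remains, and if so we delete one of its edges. The result is a forest $F$ with between $1$ and $i_0$ paths.

Both endpoints of a deleted edge lie on paths from then on, whereas an added edge has an endpoint on a cycle. So the deleted edges are distinct, and none belongs to $F$.

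Consider a run $\rho$ with $r$ steps, whose chosen cycles have lengths $k_1,\dots,k_r$. At step $s$ at least $r-s+1$ cycles are eligible. Under (P4), the run therefore has probability at most $\frac1{r!}\prod_s\frac{500}{dk_s}$. If it starts from a subgraph with $i$ paths, put
\[
\omega(\rho)=\frac{n^{-2i}}{r!}\prod_{s=1}^r\frac{500}{dk_s}.
\]
Let $F(\rho)$ be its final forest and $D(\rho)$ its set of deleted edges. Under (P4), the remaining part of $\Phi(G)$ is at most
\[
\Xi(G)=\sum_\rho\omega(\rho)\,\mathbf 1\{F(\rho)\cup D(\rho)\subseteq G\}.
\]
Here the sum is over all runs in $K_n$ that start with at most $i_0$ components.

\emph{Counting runs backwards.}
We claim that, for every forest $F$ in $K_n$ with $l$ paths,
\begin{equation}\label{eq:back}
\sum_{\rho:\,F(\rho)=F}\omega(\rho)\,p^{|D(\rho)|}\le n^{O(1)}\alpha_l .
\end{equation}
Suppose a step produces a subgraph with $h$ paths. In it, $b$ is the end of a path whose first $k_s$ vertices are the opened cycle and whose next vertex is $z$. So $b$ and $k_s$ determine $a$ and $z$. In type I, $z'$ is also the end of a path. Each of $b$ and $z'$ has at most $2h$ possible values. Put $\Lambda=\sum_{j\le n}1/j$. Undoing a step of type I contributes a total factor of at most
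\[
(2h)^2p^2\,\frac{500\Lambda}{d}=2000K\Lambda\,\frac{\alpha_h}{\alpha_{h-1}} .
\]
Undoing a step of type II contributes at most $2hp\cdot500\Lambda/d\le1000\Lambda$. Undoing the last deletion, if there is one, contributes at most $lp\le Kn\,\alpha_l/\alpha_{l-1}$. Finally, $n^{-2i}\le\alpha_i$, because $d\ge K$. The ratios telescope, so the left side of \eqref{eq:back} is at most
\[
\alpha_l(1+Kn)\sum_{r\ge0}\frac{(3000K\Lambda)^r}{r!}=n^{O(1)}\alpha_l .
\]

\emph{A normalized first moment.}
The function $\Psi$ is increasing in $G$, and it is positive whenever $G$ contains some $F(\rho)$. Hence, for disjoint sets $F=F(\rho)$ and $D=D(\rho)$,
\[
\E\frac{\mathbf 1\{F\cup D\subseteq G\}}{\Psi(G)}
=p^{|F|+|D|}\,\E\frac1{\Psi(G\cup F\cup D)}
\le p^{|D|}\,\E\frac{\mathbf 1\{F\subseteq G\}}{\Psi(G)},
\]
with the convention $0/0=0$. Sum over $\rho$, using \eqref{eq:back} and the definition of $\Psi$. This gives $\E[\Xi/\Psi]\le n^{O(1)}$, and Markov's inequality completes the proof.
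\end{proof}

\subsection{Rotations}\label{sec:walk}

A \emph{marked forest} is a triple $(F,u,v)$, where $F$ is a forest and $u\ne v$ have degree at most one in $F$. If $F$ has at least two paths, we require $u$ and $v$ to lie on different paths.

Suppose $z\ne v$, $vz\notin F$ and $\deg_Fz=2$. A \emph{rotation} at $v$ with \emph{pivot} $z$ replaces $(F,u,v)$ by
\[
(F+vz-v'z,\ u,\ v'),
\]
where $v'$ is a neighbor of $z$ in $F$ for which the result is a marked forest. Such a $v'$ always exists. If $z$ is on the path of $v$, take its neighbor towards $v$. Otherwise, if $z$ is on the path of $u$, take its neighbor away from $u$. In the remaining case either neighbor works. So each pivot gives one or two rotations. A rotation preserves the number of paths, and its reverse is a rotation with the same pivot. Rotations at $u$ are defined symmetrically.

Fix a graph $\Gamma$ and a vertex set $L$. Consider only marked forests with $u,v\notin L$, and only rotations whose added and deleted edges both lie in $\Gamma$. These define two undirected graphs on marked forests, one for rotations at $v$ and one for rotations at $u$. Call a marked forest \emph{good} if it has degree at least $c_1d$ in both, where $c_1=1/3200$.

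The \emph{rotation walk} has two phases. It takes $t$ steps of simple random walk in the first graph, and then $t$ steps in the second. A vertex is \emph{touched} if it has been the moving mark or a pivot in the current phase. Let $U$ consist of the touched vertices and their neighbors in the forest with which the phase began. The walk is killed if
\begin{enumerate}
\item[(K1)] it is at a marked forest that is not good, or
\item[(K2)] it chooses a pivot in the current set $U$.
\end{enumerate}
For a given start, let $\nu(x,y)$ be the probability that the walk survives and ends with marks $(x,y)$. Let $B$ be the set of ordered pairs with $\nu(x,y)\ge1/(8n^2)$. Note that $B$ depends only on $\Gamma$, $L$ and the start.

\begin{lemma}\label{lem:spread}
There is an absolute constant $c_2>0$ with the following property. Suppose $G$ satisfies (P3) and (P5), and $\Gamma\subseteq G$. From any start, the walk is killed by (K2) with probability $o(1)$. If it survives with probability at least $1/4$, then $|B|\ge c_2n^2$.
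\end{lemma}

\begin{proof}
Consider one phase, with initial forest $F$ and successive moving marks $v_0,v_1,\dots$. While the walk survives, each pivot is untouched, so its two forest edges are still those of $F$. The new mark is thus an $F$-neighbor of the pivot, and it is untouched by the definition of $U$. In particular the $v_s$ are distinct.

The conditional probability of (K2) at step $s$ is at most $2|N_G(v_s)\cap U|/(c_1d)$. Along any trajectory these probabilities sum to at most $4e_G(U)/(c_1d)$, where $U$ is the final set and $e_G(U)$ is the number of edges it spans. We have $|U|\le6t+3=O(\log n/\log\log n)$. The sum is $O(t/d)$ by (P5) if $d\le\log^2n$, and it is $O(t^2/d)$ otherwise. In both cases it is $o(1)$.

Let $\nu_s(x)$ be the probability that the walk survives $s$ steps of the phase and $v_s=x$. Entrywise,
\[
\nu_{s+1}\le\frac1{c_1d}A_FA_G\,\nu_s .
\]
Since $\|A_F\|\le2$ and $\|\nu_s\|_1\le1$, (P3) gives
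\[
\|\nu_{s+1}\|_2\le\frac2{c_1\sqrt n}+\frac{2C_0}{c_1\sqrt d}\|\nu_s\|_2
\le\frac2{c_1\sqrt n}+d^{-1/4}\|\nu_s\|_2 .
\]
As $d^{-t/4}\le n^{-1/2}$, we get $\|\nu_t\|_2\le C_1/\sqrt n$ with $C_1=5/c_1$.

The second phase keeps the mark $v$ fixed, and the last bound holds for it from every start. By the triangle inequality, $\|\nu(\cdot,y)\|_2\le\nu_t(y)\,C_1/\sqrt n$, where $\nu_t$ refers to the first phase. Hence $\|\nu\|_2^2\le C_1^4/n^2$. If $\nu$ has mass at least $1/4$, then $\nu(B)\ge1/8$. Cauchy--Schwarz now gives $|B|\ge n^2/(64C_1^4)$.
\end{proof}

\subsection{Joining the paths via sprinkling}

From now on, let $\Gamma$ contain each edge of $G$ independently with probability $1/2$. Call $\Gamma$ \emph{suitable} if the following holds for every set $L$ and every start contained in $G$: whenever $|B|\ge c_2n^2$, at least $c_2n^2p/12$ pairs of $B$ are edges of $G$.

\begin{lemma}\label{lem:suitable}
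Whp $\Gamma$ is suitable.
\end{lemma}

\begin{proof}
Fix $L$ and a marked forest $(F,u,v)$ in $K_n$. Condition on $\Gamma$, which determines $B$, and on the event $F\subseteq G$. The pairs outside $F$ are then edges of $G$ independently, each with probability at least $p/2$. If $|B|\ge c_2n^2$, then $B$ covers at least $c_2n^2/3$ unordered pairs outside $F$. By the Chernoff bound, the required inequality fails with probability at most $e^{-c_2nd/48}$.

The expected number of forests in $G$ is at most $\sum_{j\le n}(nd)^j/j!\le(ed)^n$. So the total failure probability is at most $2^nn^2(ed)^ne^{-c_2nd/48}=o(1)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:join}]
Whp $G$ satisfies (P1)--(P5), and $\Gamma$ is suitable with conditional probability at least $2/3$ given $G$. Fix such a $G$ with minimum degree at least two, and fix $i\le i_0$. Let $L$ be the set of low vertices.

Let $\M$ be the set of marked forests in $G$ with $i$ paths, and let $\J\subseteq\M$ consist of those with $uv\in G$. Adding $uv$ produces a forest with $i-1$ paths, or a Hamiltonian cycle if $i=1$. Therefore
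\[
|\J|\le2nf_{i-1},\qquad |\M|\ge i^2f_i/2 .
\]
It suffices to prove $|\J|\ge\eta p|\M|$ for an absolute constant $\eta>0$, since we can then take $K=4/\eta$. Suppose instead that
\begin{equation}\label{eq:contra}
|\J|<\eta p|\M|,
\end{equation}
where $\eta$ is small enough for the estimates below. No other constant will depend on $\eta$.

\emph{Step 1: moving the marks off low vertices.}
Let $\M'\subseteq\M$ consist of the triples with $u,v\notin L$. Take $(F,u,v)\in\M$ with $v$ low, and choose an edge $vz\in G\setminus F$. There are three cases.
\begin{itemize}
\item If $\deg_Fz=2$, rotate with pivot $z$. By (P2), the new mark $v'$ is not low. Moreover, $v$ is the only low vertex within distance two of $v'$, and $z$ is their only common neighbor. So this map is injective.
\item If $\deg_Fz\le1$ and $z$ is not on the path of $u$, pass to $(F,u,z)$. By (P2), $z$ is not low and $v$ is its only low neighbor. So this map is injective too.
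\item Otherwise $(F,z,v)\in\J$, and this triple leaves at most two possibilities for $u$.
\end{itemize}
Hence $|\M|$ is at most $2|\J|$ plus three times the number of triples with $v\notin L$. Applying the same argument to $u$ gives $|\M|\le9|\M'|+8|\J|$. By \eqref{eq:contra}, $|\M'|\ge|\M|/10$.

\emph{Step 2: most triples are good.}
Call a triple of $\M'$ \emph{crowded} if one of its marks has at least $d/400$ neighbors in $G$ that are ends of other paths of $F$. Each such neighbor gives a member of $\J$, and the other mark has at most $2i$ possible values. So the number of crowded triples is at most
\[
2\cdot\frac{400}d\cdot2i\,|\J|\le1600\,\eta\,\frac in\,|\M|=O(\eta/t)\,|\M| .
\]

Consider a mark $v$ of a triple in $\M'$ that is not crowded. It has at least $d/100$ neighbors in $G$. Discard its neighbor in $F$ and all ends of paths. Also discard any neighbor that is adjacent to a low vertex; by (P2) there is at most one. At least $d/200$ pivots remain, and each gives a rotation within $\M'$.

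Each edge of $F$ is deleted by at most two of these rotations. So at least $d/400$ of them use pairwise disjoint pairs of edges. Each of those has both edges in $\Gamma$ with probability $1/4$, independently. By the Chernoff bound, the triple fails to be good with probability $e^{-\Omega(d)}=o(1/t)$.

By Markov's inequality, we can therefore fix a suitable $\Gamma$ for which at most $\big(O(\eta)+o(1)\big)|\M'|/t$ triples of $\M'$ are not good.

\emph{Step 3: running the walk.}
Start the rotation walk from a uniform member of $\M'$. It stays in $\M'$. By (P1), all degrees in the two rotation graphs are at most $20d$, and good triples have degree at least $c_1d$. The measure proportional to the degree is invariant for simple random walk. So each phase multiplies the largest probability of a triple by at most $20/c_1$. Thus, at every time, each triple is occupied with probability at most
\begin{equation}\label{eq:density}
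C_2/|\M'|,\qquad C_2=(20/c_1)^2 .
\end{equation}
By Step 2 and a union bound over the $2t+1$ times, (K1) has probability $O(\eta)+o(1)\le1/4$. By Lemma~\ref{lem:spread}, (K2) has probability $o(1)$. So the walk survives with probability at least $1/2$. It follows that at least a third of the starts give survival probability at least $1/4$.

For each such start, $|B|\ge c_2n^2$ by Lemma~\ref{lem:spread}. Since $\Gamma$ is suitable, the walk then ends in $\J$ with probability at least
\[
\frac{c_2n^2p}{12}\cdot\frac1{8n^2}=\frac{c_2p}{96}.
\]
Averaging over the start, it ends in $\J$ with probability at least $c_2p/288$. On the other hand, by \eqref{eq:density}, \eqref{eq:contra} and Step 1, this probability is at most $C_2|\J|/|\M'|\le10C_2\eta p$. For small $\eta$ this is a contradiction.
\end{proof}

\section{Discussion and future work}\label{sec:disc}

We have shown that independent random edges cannot hide a cycle from efficient search, at any density. In particular, the recovery threshold of \cite{GSXY} is not a barrier to finding a cycle of the planted length. We have also shown that Hamiltonian cycles in $\G(n,p)$ can be approximately counted and sampled as soon as they exist. Several questions remain.

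\begin{itemize}
\item Can a hidden Hamiltonian cycle be found in nearly linear time for every constant $\lambda$? Can it be found deterministically in polynomial time?
\item Suppose the background graph $G_0$ is arbitrary and unknown, and only $H^*$ is random. Can a Hamiltonian cycle still be found efficiently? Lemma~\ref{lem:planted} needs the law of the background.
\item Can an exactly longest cycle of $\G(n,\lambda/n)$ be found in polynomial time for every $\lambda>1$? By Proposition~\ref{prop:mix}, it would suffice to find polynomially bounded activities under which the longest cycles have inverse polynomial probability.
\end{itemize}

\appendix
\section{Typical properties of the random graph}\label{app:typical}

\begin{proof}[Proof of Lemma~\ref{lem:typical}]
By the Chernoff bound, a given degree exceeds $10d$ with probability at most $(e/10)^{10d}=o(1/n)$. This proves (P1).

Similarly, $\PP\big(\mathrm{Bin}(n-5,p)\le d/100\big)\le e^{-0.9d}$. So the expected number of paths of length at most $4$ joining two low vertices is $O(nd^4e^{-1.8d})=o(1)$. The expected number of cycles of length at most $4$ through a low vertex is $O(d^4e^{-0.9d})=o(1)$. This proves (P2).

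For $d\ge\log n$, whp $\|A_G-\E A_G\|=O(\sqrt d)$; see \cite{FO} or \cite[Theorem 5.2]{LR}. Since $\E A_G=p\mathbf 1\mathbf 1^{\!\top}-pI$, this gives (P3).

For (P4), at least half of the vertices of a cycle are not low, by (P2). If $|U|\le n/400$, then by (P3) the number of edges leaving $U$ is at least
\[
\frac{d|U|}{200}-p|U|^2-C_0\sqrt d\,|U|\ge\frac{d|U|}{500}.
\]
If $n/400<|U|\le n/2$, then by (P3) it is at least
\[
p|U|(n-|U|)-C_0\sqrt{dn|U|}\ge\big(d/2-20C_0\sqrt d\big)|U|\ge\frac{d|U|}{500}.
\]

Finally, if $d\le\log^2n$, the expected number of sets violating (P5) is at most
\[
\sum_{1\le s\le\log n}\binom ns\binom{\binom s2}{2s}p^{2s}
\le\sum_{1\le s\le\log n}\Big(\frac{e^3sd^2}{n}\Big)^s=o(1). \qedhere
\]
\end{proof}

\begin{thebibliography}{99}
\bibitem{BDTWX} V. Bagaria, J. Ding, D. Tse, Y. Wu and J. Xu. Hidden Hamiltonian cycle recovery via linear programming. \emph{Operations Research} 68, 2020.
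\bibitem{Bol} B. Bollob\'as. The evolution of sparse graphs. In \emph{Graph Theory and Combinatorics}, Academic Press, 1984.
\bibitem{BFF} B. Bollob\'as, T. Fenner and A. Frieze. An algorithm for finding Hamilton paths and cycles in random graphs. \emph{Combinatorica} 7, 1987.
\bibitem{BFS} A. Broder, A. Frieze and E. Shamir. Finding hidden Hamiltonian cycles. \emph{Random Structures \& Algorithms} 5, 1994. Preliminary version in STOC 1991.
\bibitem{DFJ} M. Dyer, A. Frieze and M. Jerrum. Approximately counting Hamilton paths and cycles in dense graphs. \emph{SIAM J. Comput.} 27, 1998.
\bibitem{FO} U. Feige and E. Ofek. Spectral techniques applied to sparse random graphs. \emph{Random Structures \& Algorithms} 27, 2005.
\bibitem{FJMRW} A. Frieze, M. Jerrum, M. Molloy, R. Robinson and N. Wormald. Generating and counting Hamilton cycles in random regular graphs. \emph{J. Algorithms} 21, 1996.
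\bibitem{FS} A. Frieze and S. Suen. Counting the number of Hamilton cycles in random digraphs. \emph{Random Structures \& Algorithms} 3, 1992.
\bibitem{GSXY} J. Gaudio, C. Sandon, J. Xu and D. Yang. Finding planted cycles in a random graph. arXiv:2511.04058, 2025.
\bibitem{GK} R. Glebov and M. Krivelevich. On the number of Hamilton cycles in sparse random graphs. \emph{SIAM J. Discrete Math.} 27, 2013.
\bibitem{HLZ} L. Huang, P. Lu and C. Zhang. Canonical paths for MCMC: from art to science. In \emph{SODA}, 2016.
\bibitem{Jan} S. Janson. The numbers of spanning trees, Hamilton cycles and perfect matchings in a random graph. \emph{Combin. Probab. Comput.} 3, 1994.
\bibitem{Jer} M. Jerrum. Large cliques elude the Metropolis process. \emph{Random Structures \& Algorithms} 3, 1992.
\bibitem{JS} M. Jerrum and A. Sinclair. Approximating the permanent. \emph{SIAM J. Comput.} 18, 1989.
\bibitem{KS} J. Koml\'os and E. Szemer\'edi. Limit distribution for the existence of Hamiltonian cycles in a random graph. \emph{Discrete Math.} 43, 1983.
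\bibitem{Kot} A. Kotzig. Moves without forbidden transitions in a graph. \emph{Matematick\'y \v{C}asopis} 18, 1968.
\bibitem{LS} C. Lee and B. Sudakov. Dirac's theorem for random graphs. \emph{Random Structures \& Algorithms} 41, 2012.
\bibitem{LR} J. Lei and A. Rinaldo. Consistency of spectral clustering in stochastic block models. \emph{Ann. Statist.} 43, 2015.
\bibitem{McQ} C. McQuillan. Approximating Holant problems by winding. arXiv:1301.2880, 2013.
\bibitem{Posa} L. P\'osa. Hamiltonian circuits in random graphs. \emph{Discrete Math.} 14, 1976.
\end{thebibliography}

\end{document}
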